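\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
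\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Integral Hodge classes on hyperk\"ahler varieties]{Failure of the integral Hodge conjecture for hyperk\"ahler varieties: the generalized Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the integral Hodge conjecture fails for hyperk\"ahler varieties in every even dimension at least $4$. The counterexamples are explicit non-torsion classes of middle degree on generalized Kummer varieties, which can be chosen to be defined over $\Q$. We also prove that the conjecture fails for a very general polarized variety of generalized Kummer type, whatever the polarization.
\end{abstract}

\maketitle

\section{Introduction}
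\label{sec:intro}

\subsection{}
This paper is concerned with the question of whether hyperk\"ahler varieties satisfy the \emph{integral Hodge conjecture}. We answer it in the negative in every even dimension at least $4$, by studying algebraic cycles of middle dimension on generalized Kummer varieties.

\subsection{}
Let $X$ be a smooth complex projective variety, and let $\Hb^i(X)$ denote the quotient of $H^i(X,\Z)$ by its torsion. Inside $\Hb^{2k}(X)$ we have the group $\Hdg^k(X)$ of classes of type $(k,k)$, and its subgroup $\Alg^k(X)$ generated by the classes of subvarieties. The integral Hodge conjecture for $X$ implies the vanishing of
\begin{equation}\label{eqn:defect}
D^k(X):=\Hdg^k(X)/\Alg^k(X)
\end{equation}
for all $k$. The first counterexamples to the conjecture, due to Atiyah and Hirzebruch~\cite{ah}, were torsion classes. Koll\'ar~\cite{kollar} showed that~\eqref{eqn:defect} can be nonzero too.

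For varieties with trivial canonical bundle the problem is more delicate. The conjecture holds for such threefolds~\cite{voisin,totaro}, and its failure for abelian varieties was established only recently, by Engel, de Gaay Fortman and Schreieder~\cite{egs}. For hyperk\"ahler varieties, the earlier results known to us are all positive. Mongardi and Ottem~\cite{mo} proved the conjecture for curve classes on varieties of $\mathrm{K3}^{[n]}$ type and of generalized Kummer type. For the latter varieties, the Hodge conjecture with rational coefficients was proved by Floccari and Varesco~\cite{fv} in dimension $4$ and by Floccari~\cite{floccari} in dimension $6$; the other dimensions are treated in the recent preprints of Floccari and Fu~\cite{ff} and of Wen and Wen~\cite{ww}.

\subsection{}
Let $A$ be an abelian surface, let $n\geq3$, and let $K$ be the generalized Kummer variety of dimension $2n-2$ attached to $A$. Each $n$-torsion point $p$ of $A$ determines a subvariety $B_p\subset K$ of dimension $n-1$. Suppose that $A$ degenerates to a torus at some discrete valuation for which $n$ is a unit, and let $M\cong(\Z/n)^2$ be the group of those $n$-torsion points which specialize to that torus. We prove in Theorem~\ref{thm:congruence} that every algebraic cycle $Z$ of dimension $n-1$ on $K$ satisfies
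\begin{equation}\label{eqn:intro}
\sum_{p\in M}\chi(p)\,(Z\cdot B_p)\equiv 0 \pmod n
\qquad\text{for all characters $\chi$ of $M$.}
\end{equation}
In Theorem~\ref{thm:main} we exhibit an integral Hodge class which violates~\eqref{eqn:intro}. Its order in $D^{n-1}(K)$ is $n$ if $n$ is odd, and $n/2$ or $n$ if $n$ is even. For example, the integral Hodge conjecture fails in degree $4$ on the generalized Kummer fourfold of $E\times E$, where $E$ is the elliptic curve $y^2+y=x^3-x^2$.

The class in question remains a Hodge class when $K$ is deformed. This leads to Theorem~\ref{thm:deformation}: the conjecture fails at the very general point of every component of the moduli space of polarized varieties of generalized Kummer type.

\subsection{}
Our construction has a parallel in the work of Achar, Henderson, Juteau and Riche~\cite{ahjr} on the modular generalized Springer correspondence. In characteristic zero, a simple perverse sheaf on the nilpotent cone of $\SL(n)$ whose central character has order $n$ is cuspidal, and it is split off from the other simple objects. The idea of~\cite[\S\S2.7--2.8]{ahjr} is to exploit the breakdown of this splitting modulo a prime $\ell$. If $n$ is a power of $\ell$, the central character reduces to the trivial one, and a cuspidal object turns up inside the Springer sheaf of $\GL(n)$. The objects which can no longer be split apart are then told apart by their Fourier transforms.

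In our setting the Springer resolution is replaced by the Hilbert--Chow morphism (an analogy developed, for the affine plane, by Braden and Mautner~\cite{bm}), and the centre of $\SL(n)$ by the group $A[n]$. A cohomology class whose character has order $n$ is again `cuspidal': it is a rational combination of the $[B_p]$. Over $\Z$ such classes do not split off, and we extract one with denominator $n$ from a class which need not be a Hodge class at all. The left-hand side of~\eqref{eqn:intro} is the Fourier transform, here on a finite group, that tells it apart from the algebraic classes. What we take from~\cite{ahjr} is the analogy with cuspidal objects; none of its theorems is needed in the proofs.

\subsection{}
Several other ingredients have antecedents. For $n=3$, integral classes of the kind we use appear in the work of Hassett and Tschinkel~\cite{ht} and of Kapfer and Menet~\cite{km}; the new point is that some of them are not algebraic. Degenerating an elliptic curve to disprove the integral Hodge conjecture is an idea of Benoist and Ottem~\cite{bo}, recast by Colliot-Th\'el\`ene~\cite{ct} by means of a method of Gabber. The closest earlier counterexamples are those of Diaz~\cite{diaz}, which come from the unramified cohomology of quotients of abelian varieties by $\pm1$. Our obstruction is of a different nature. We move a cycle from $K$ to an abelian variety along the correspondence of~\cite{bkr,haiman}, specialize it to a torus, and apply Moody's induction theorem~\cite{moody} for crystallographic groups.

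The method says nothing about the other known deformation types of hyperk\"ahler varieties, nor about abelian surfaces which do not degenerate to a torus.

\subsection{Organization of the paper}
Section~\ref{sec:background} collects what we need about generalized Kummer varieties, cuspidal classes, equivariant sheaves on tori, and degenerations. The congruence~\eqref{eqn:intro} and the resulting counterexamples are the subject of Section~\ref{sec:main}; see Theorems~\ref{thm:congruence}, \ref{thm:main} and~\ref{thm:prime}. Section~\ref{sec:deformation} treats polarized deformations.

\section{General background}
\label{sec:background}

We fix an integer $n\geq 2$ and set $\zeta=e^{2\pi i/n}$. A class in $\Hb^{2k}(X)$ will be called \emph{algebraic} if it lies in $\Alg^k(X)$. Thus, when we show that a class is not algebraic, none of its lifts to $H^{2k}(X,\Z)$ is the class of a cycle.

\subsection{Generalized Kummer varieties}
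\label{ss:kummer}

Let $A$ be a complex torus of dimension $2$, and let $A^{[n]}$ be its Hilbert scheme (or Douady space) of $n$ points. The fibre over $0$ of the summation map $A^{[n]}\to A$ is denoted by $K=K(A)$. By~\cite{beauville}, it is a hyperk\"ahler manifold of dimension $2n-2$, which is projective if $A$ is. Put
\[
V:=\{(v_1,\dots,v_n)\in A^n\mid v_1+\dots+v_n=0\},
\]
and let $\pi:K\to V/\fS_n$ be the Hilbert--Chow morphism. The group $\Gamma:=A[n]$ acts on $K$ and on $V$ by translations.

For $p\in\Gamma$, let $B_p\subset K$ be the set of subschemes supported at $p$. It is an irreducible projective variety of dimension $n-1$, by~\cite{briancon}. Let $b_p\in\Hb^{2n-2}(K)$ be its class. We let $\Gamma$ act on cohomology by push-forward, so that $t_*b_p=b_{p+t}$. The locus in $A^{[n]}$ of subschemes supported at a single point has intersection number $(-1)^{n-1}n$ with $B_p$, by~\cite{es}, and its class restricts to $\sum_q b_q$ on $K$. Since the $B_q$ are disjoint, it follows that
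\begin{equation}\label{eqn:es}
b_p\cdot b_q=(-1)^{n-1}n\,\delta_{p,q}.
\end{equation}

We will need to vary the complex structure of $A$. Let $\cJ\cong\GL^+(4,\R)/\GL(2,\C)$ be the connected complex manifold of complex structures on $H_1(A,\R)$ inducing the given orientation. Each $J\in\cJ$ defines a complex torus $A_J$ with the same underlying group as $A$. The $K(A_J)$ form a smooth proper family over $\cJ$, in which the classes $b_p$ are flat.

\subsection{Curvilinear coordinates}
\label{ss:coordinates}

Use the exponential map to identify a small neighbourhood of $0$ in $A$ with a ball in $\C^2$, with linear coordinates $(x,y)$. The subschemes of this ball on which $x$ is an embedding form an open subset of $A^{[n]}$. Their ideals can be written uniquely as
\[
\bigl(x^n+a_1x^{n-1}+\dots+a_n,\ \ y-c_0-c_1x-\dots-c_{n-1}x^{n-1}\bigr).
\]
The corresponding $0$-cycle is $\sum_i(x_i,y_i)$, where the $x_i$ are the roots of the first polynomial and $y_i=\sum_jc_jx_i^j$. Such a subscheme belongs to $K$ exactly when
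\[
a_1=0\qquad\text{and}\qquad c_0=-\frac1n\sum_{j\geq1}c_j\sum_i x_i^j .
\]
We obtain an open subset $U\subset K$ with holomorphic coordinates $a_2,\dots,a_n$, $c_1,\dots,c_{n-1}$. The nonempty set $B_0\cap U$ is given by $a_2=\dots=a_n=0$, and $c_0$ vanishes on it.

\subsection{Cuspidal classes}
\label{ss:cuspidal}

In the rest of this section and in Section~\ref{sec:main}, $A$ is an abelian surface.

\begin{defn}
A class in $H^\bullet(K,\C)$ or in $\Hb^\bullet(K)$ is called \emph{cuspidal} if it lies in the sum of the eigenspaces of $\Gamma$ in $H^\bullet(K,\C)$ for the characters of order exactly $n$.
\end{defn}

The next statement is a known consequence of the work of G\"ottsche and Soergel~\cite{gs}; compare~\cite[\S6]{ff}. It plays for us the role that~\cite[Lemma~2.24]{ahjr} plays for $\SL(n)$.

\begin{prop}\label{prop:cuspidal}
If $\chi$ is a character of $\Gamma$ of order $n$, then the $\chi$-eigenspace in $H^\bullet(K,\C)$ has dimension $1$, and is contained in the span of the $b_p$.
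\end{prop}

\begin{proof}
For a partition $\lambda=(\lambda_1,\dots,\lambda_r)$ of $n$, let
\[
V_\lambda:=\{(v_1,\dots,v_r)\in A^r\mid \textstyle\sum_i\lambda_iv_i=0\},
\]
and let $W_\lambda\subset\fS_r$ be the group permuting equal parts. The variety $V_\lambda/W_\lambda$ maps finitely and birationally onto the closure of the stratum of type $\lambda$ in $V/\fS_n$. This stratum has codimension $2(n-r)$, and the fibres of $\pi$ over it are irreducible of dimension $n-r$. As in~\cite{gs}, the decomposition theorem for the semismall map $\pi$ therefore gives
\begin{equation}\label{eqn:gs}
H^i(K,\C)\cong\bigoplus_\lambda H^{i-2(n-r)}(V_\lambda,\C)^{W_\lambda}.
\end{equation}
The decomposition of a semisimple perverse sheaf by supports is canonical, and the local systems that occur are trivialized by the fundamental classes of the fibres. So~\eqref{eqn:gs} is $\Gamma$-equivariant, where $t\in\Gamma$ acts on $V_\lambda$ as translation by $(t,\dots,t)$.

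Let $e=\gcd(\lambda_1,\dots,\lambda_r)$. The subgroup of $V_\lambda$ defined by $\sum_i(\lambda_i/e)v_i=0$ is isomorphic to $A^{r-1}$, hence connected, and it contains $(t,\dots,t)$ for all $t\in A[n/e]$. Thus $A[n/e]$ acts trivially on $H^\bullet(V_\lambda,\C)$, and the characters occurring there have order dividing $e$. If $\lambda\neq(n)$, then $e<n$. If $\lambda=(n)$, then $V_\lambda=\Gamma$ and each character occurs once. This proves the first assertion. The second follows, since by~\eqref{eqn:es} the $b_p$ span a copy of the regular representation of $\Gamma$.
\end{proof}

\begin{cor}\label{cor:cuspidal}
Every cuspidal class $\alpha\in\Hb^{2n-2}(K)$ satisfies
\[
n\alpha=(-1)^{n-1}\sum_{p\in\Gamma}(\alpha\cdot b_p)\,b_p .
\]
In particular, $\alpha$ is a Hodge class and $n\alpha$ is algebraic.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:cuspidal}, $\alpha$ is a linear combination of the $b_p$. Its coefficients are determined by~\eqref{eqn:es}.
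\end{proof}

The projector onto the cuspidal classes has denominators. We use the following integral substitute: for $t\in\Gamma$ of order $n$, put
\begin{equation}\label{eqn:theta}
\Theta_t:=\prod_{\substack{\ell\mid n\\ \ell\text{ prime}}}\Bigl(1-\bigl(\tfrac n\ell t\bigr)_*\Bigr).
\end{equation}

\begin{lem}\label{lem:theta}
For any $\alpha\in\Hb^{2n-2}(K)$, the class $\Theta_t\alpha$ is cuspidal.
\end{lem}

\begin{proof}
On the $\chi$-eigenspace, $\Theta_t$ is the scalar $\prod_\ell(1-\chi(t)^{n/\ell})$. This is zero unless $\chi(t)$ has order $n$, in which case $\chi$ has order $n$.
\end{proof}

\subsection{Trace functions}
\label{ss:traces}

Let $C=\langle g\rangle$ be a cyclic group of order $n$. Let $k$ be an algebraically closed field in which $n$ is invertible, equipped with an identification $\mu_n(k)=\mu_n(\C)$. For a finite-dimensional $k[C]$-module $N$, with $g$-eigenspaces $N_\omega$, we set $\tr(g,N):=\sum_\omega \omega\dim N_\omega\in\Z[\zeta]$.

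If $Y$ is a smooth $k$-variety with an action of $C$, we denote by $G_0^C(Y)$ the Grothendieck group of $C$-equivariant coherent sheaves on $Y$. The \emph{trace function} of such a sheaf $\cF$ is the function on the set of fixed points given by
\[
\tau_\cF(p):=\sum_i(-1)^i\tr\bigl(g,\Tor_i^{\cO_{Y,p}}(\cF_p,k)\bigr)\in\Z[\zeta].
\]
It is additive in exact sequences, so $\tau_\phi$ is defined for all $\phi\in G_0^C(Y)$.

When $Y$ is a torus, trace functions are controlled by the following result. Here $G_0$ is the Grothendieck group of finitely generated modules.

\begin{thm}[Moody~\cite{moody}]\label{thm:moody}
Let $\Delta$ be a virtually polycyclic group. Then $G_0(k[\Delta])$ is generated by the images of the induction maps $G_0(k[H])\to G_0(k[\Delta])$, where $H$ runs over the finite subgroups of $\Delta$.
\end{thm}

\begin{cor}\label{cor:torus}
Let $T$ be a torus over $k$ on which $C$ acts by group automorphisms, and assume that the group of fixed points $T(k)^C$ is killed by $n$. Then for any $\phi\in G_0^C(T)$, the function $\tau_\phi$ is a $\Z[\zeta]$-linear combination of characters of $T(k)^C$.
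\end{cor}

\begin{proof}
Let $\Lambda$ be the character lattice of $T$, and let $\Delta=\Lambda\rtimes C$. Equivariant coherent sheaves on $T$ are the same as finitely generated $k[\Delta]$-modules. A finite subgroup $H\subset\Delta$ meets $\Lambda$ trivially, so it maps isomorphically onto a subgroup $C'\subset C$. By Theorem~\ref{thm:moody} we may assume that $\phi$ is the class of the module $\cF$ induced from a character $\psi:H\to\mu_n(k)$. This module is a direct sum of free $k[\Lambda]$-modules of rank one, indexed by $C/C'$ and permuted accordingly by $C$.

If $C'\neq C$, the fibre of $\cF$ at a fixed point is induced from $C'$, and so $\tau_\cF=0$. If $C'=C$, then $H$ is generated by an element $\lambda g$ with $\lambda\in\Lambda$. In this case $\cF$ is free of rank one, on a generator $v$ such that $gv=\psi(\lambda g)\lambda^{-1}v$. Hence $\tau_\cF(p)=\psi(\lambda g)\lambda(p)^{-1}$, which is a root of unity times a character.
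\end{proof}

\subsection{Toric degenerations}
\label{ss:degenerations}

\begin{defn}\label{def:degeneration}
A \emph{toric degeneration} of $A$ consists of a discrete valuation ring $R\subset\C$ in which $n$ is invertible, a smooth separated commutative group scheme $\cA$ of finite type over $R$ whose special fibre is a torus, and an isomorphism $\cA\otimes_R\C\cong A$.
\end{defn}

\begin{rmk}\label{rmk:examples}
Let $E$ be an elliptic curve whose $j$-invariant is either transcendental, or algebraic and non-integral at some prime not dividing $n$. Then $\Q(j(E))$ has a discrete valuation for which $n$ is a unit and $j(E)$ has a pole, and $E$ acquires multiplicative reduction there over a finite extension. The square of the identity component of its N\'eron model is a toric degeneration of $E\times E$.
\end{rmk}

Let $F$ be the fraction field of $R$. Any finitely generated extension of $F$ in $\C$ is the fraction field of a discrete valuation ring dominating $R$: take the Gauss valuation for a transcendence basis, and extend it to the remaining finite extension. So we can enlarge $R$, and we will always assume that $F$ contains $\zeta$ and that the points of $\Gamma$ are defined over $F$. We then define the \emph{toric subgroup}
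\[
M:=\cA(R)[n]\subset\Gamma .
\]

\begin{lem}\label{lem:toric}
Reduction maps $M$ isomorphically onto the $n$-torsion subgroup of the geometric special fibre of $\cA$. In particular, $M\cong(\Z/n)^2$.
\end{lem}

\begin{proof}
The scheme $\cA[n]$ is \'etale over $R$, so the assertion holds for $\cA(R^{\mathrm{sh}})[n]$, where $R^{\mathrm{sh}}$ is a strict henselization of $R$. Each point of this group is generically defined over $F$. Since $R^{\mathrm{sh}}\cap F=R$, it is an $R$-point.
\end{proof}

\section{Algebraic cycles on generalized Kummer varieties}
\label{sec:main}

In this section we fix a toric degeneration of $A$, with toric subgroup $M$.

\subsection{The Fourier transform of a class}
\label{ss:fourier}

For $\alpha\in\Hb^{2n-2}(K)$ and a character $\chi:M\to\C^\times$, we set
\[
\widehat\alpha(\chi):=\sum_{p\in M}\chi(p)\,(\alpha\cdot b_p)\in\Z[\zeta].
\]
Since $t_*\alpha\cdot b_p=\alpha\cdot b_{p-t}$, we have
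\begin{equation}\label{eqn:translation}
\widehat{t_*\alpha}(\chi)=\chi(t)\,\widehat\alpha(\chi)\qquad\text{for $t\in M$.}
\end{equation}

\begin{lem}\label{lem:u}
There exist a subgroup $M'\subset\Gamma$ with $\Gamma=M'\oplus M$, and a class $u\in\Hb^{2n-2}(K)$, such that
\[
u\cdot b_p=\begin{cases}1&\text{if $p\in M'$,}\\0&\text{otherwise.}\end{cases}
\]
In particular, $\widehat u(\chi)=1$ for all $\chi$.
\end{lem}

\begin{proof}
Identify $\Gamma$ with $H_1(A,\Z)/n$. The free $\Z/n$-submodule $M$ has a free complement, and $\SL(4,\Z)\to\SL(4,\Z/n)$ is surjective. Hence there is a decomposition $H_1(A,\Z)=L'\oplus L$ into lattices of rank $2$ such that $M=L/n$. Set $M'=L'/n$.

Choose complex structures on $L'\otimes\R$ and $L\otimes\R$ whose sum $J$ lies in $\cJ$. Then $A_J$ is a product of elliptic curves $E'\times E$, with $E'[n]=M'$. Let $P\subset K(A_J)$ be the set of subschemes contained in $E'\times\{0\}$. This is the linear system of the divisor $n[0]$ on $E'$, so $P\cong\PP^{n-1}$.

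If $p\notin M'$, then $P$ does not meet $B_p$. The intersection $P\cap B_0$ is the single point $n[0]$. In the chart of \S\ref{ss:coordinates}, with $x$ a coordinate on $E'$ and $y$ a coordinate on $E$, the subvariety $P$ is given by $c_1=\dots=c_{n-1}=0$, so this intersection is transverse. As $P$ is stable under $M'$, we get $[P]\cdot b_p=1$ for all $p\in M'$. We take for $u$ the parallel transport of $[P]$ along a path in $\cJ$.
\end{proof}

We fix such a class $u$. It need not be a Hodge class on $K$.

\subsection{Statements of the main results}
\label{ss:statements}

We begin with the constraint satisfied by algebraic classes.

\begin{thm}\label{thm:congruence}
If $\alpha\in\Hb^{2n-2}(K)$ is algebraic, then $\widehat\alpha(\chi)\in n\Z[\zeta]$ for every character $\chi$ of $M$.
\end{thm}

Cuspidal classes are not subject to this constraint, as the next result shows.

\begin{thm}\label{thm:main}
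Let $t\in M$ have order $n$. Then $\Theta_tu\in\Hb^{2n-2}(K)$ is a cuspidal Hodge class, and
\begin{equation}\label{eqn:formula}
n\,\Theta_tu=(-1)^{n-1}\,\Theta_t\sum_{p\in M'}b_p .
\end{equation}
If $m\,\Theta_tu$ is algebraic for some integer $m$, then $n$ divides $2m$. In particular, for $n\geq3$ the integral Hodge conjecture fails for $K$ in degree $2n-2$.
\end{thm}

Applying this to $E\times E$, where $E$ is an elliptic curve over $\Q$ as in Remark~\ref{rmk:examples}, we obtain:

\begin{cor}\label{cor:main}
For every $k\geq 2$ there is a hyperk\"ahler variety $X$ of dimension $2k$, defined over $\Q$, such that $D^k(X)\neq0$.
\end{cor}

When $n$ is a prime $\ell$, every character of $M$ reduces to the trivial one in characteristic $\ell$, and Theorem~\ref{thm:congruence} can be reduced modulo $\ell$ to a system of linear conditions. This gives a lower bound for the size of the group~\eqref{eqn:defect}.

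\begin{thm}\label{thm:prime}
If $n=\ell$ is an odd prime, then $D^{\ell-1}(K)$ contains a subgroup isomorphic to $(\Z/\ell)^{(\ell+1)(\ell-2)/2}$.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item For $n=3$, the class of Theorem~\ref{thm:main} is $\frac13\sum_{p\in M'}(b_p-b_{p+t})$. By~\cite[Th\'eor\`eme~3.7]{ctv}, the unramified cohomology group $H^3_{\mathrm{nr}}(K,\Z/3)$ surjects onto the $3$-torsion of the group of integral Hodge classes of degree $4$ modulo classes of cycles. It is therefore nonzero.
\item For the complex structure $J$ in the proof of Lemma~\ref{lem:u}, the class $\Theta_tu$ becomes a signed sum of translates of $P$. So its non-algebraicity on $K$ cannot be detected by a topological obstruction such as that of~\cite{ah}.
\end{enumerate}
\end{rmk}

\subsection{Proof of Theorem~\ref{thm:congruence}}
\label{ss:proof-congruence}

Let the generator $g$ of $C$ act on $V$ by cyclic permutation of the coordinates. The fixed points are the $(p,\dots,p)$ with $p\in\Gamma$, and we identify them with the elements of $\Gamma$. The first step is to express intersection numbers as traces. It does not use the degeneration.

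\begin{lem}\label{lem:trace}
For any subvariety $Z\subset K$ of dimension $n-1$, there exists $\phi\in G_0^C(V)$ such that
\[
\tau_\phi(p)=n\,([Z]\cdot b_p)\qquad\text{for all $p\in\Gamma$.}
\]
\end{lem}

\begin{proof}
Let $W\subset K\times V$ be the fibre product of $K$ and $V$ over $V/\fS_n$, with its reduced structure. It is stable under $C$, which acts trivially on $K$. Let $q$ and $r$ be the projections of $K\times V$ to $K$ and $V$, and let $\phi$ be the class of the bounded equivariant complex
\[
Rr_*\bigl(q^*\cO_Z\otimes^L\cO_W\bigr).
\]
Fix $p\in\Gamma$, and consider the sheaves
\[
\cT_i:=\mathcal{T}\!or_i^{\cO_{K\times V}}\bigl(\cO_W,\cO_{K\times\{p\}}\bigr).
\]
They are coherent sheaves on $K$, supported on $B_p$, with an $\cO_K$-linear action of $C$. Let $\cT_{i,\omega}$ be the $\omega$-eigensheaf of $g$ in $\cT_i$, and let $m_{i,\omega}$ be its length at the generic point of $B_p$. Base change for the flat proper map $r$ gives
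\[
\tau_\phi(p)=\sum_{i,\omega}(-1)^i\,\omega\cdot\mathrm{Eul}\bigl(K,\cO_Z\otimes^L\cT_{i,\omega}\bigr),
\]
where $\mathrm{Eul}$ denotes the Euler characteristic of coherent cohomology. The Chern characters of $\cO_Z$ and $\cT_{i,\omega}$ vanish below degree $2n-2$, and in that degree they equal $[Z]$ and $m_{i,\omega}b_p$. By the Riemann--Roch theorem, we conclude that
\[
\tau_\phi(p)=c\,([Z]\cdot b_p),\qquad\text{where}\quad c:=\sum_{i,\omega}(-1)^i\,\omega\,m_{i,\omega}.
\]

It remains to show that $c=n$. The action of $\Gamma$ on $K\times V$ preserves $W$ and commutes with $C$, so we may assume that $p=0$. Since $B_0$ is irreducible, the lengths $m_{i,\omega}$ can be computed analytically, over the open set $U$ of \S\ref{ss:coordinates}.

Let $\fh\subset\C^n$ be the hyperplane of vectors with sum zero. Near $0$, the variety $V$ is identified with $\fh\oplus\fh$, with coordinates $\mathbf x=(x_i)$ and $\mathbf y=(y_i)$. Inside $U\times V$, the set $W$ is described by
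\[
x^n+a_2x^{n-2}+\dots+a_n=\prod_i(x-x_i),\qquad y_i=\sum_{j\geq0}c_jx_i^j .
\]
These equations express the $a_j$ and $\mathbf y$ as functions of $\mathbf x\in\fh$ and $c_1,\dots,c_{n-1}$. So $W\cap(U\times V)$ is a manifold with coordinates $(\mathbf x,c_1,\dots,c_{n-1})$.

The $\cT_i$ are the homology sheaves of the Koszul complex of $\cO_W$ with respect to $(\mathbf x,\mathbf y)$. The Koszul complex with respect to $\mathbf x$ alone is a resolution of the structure sheaf of the submanifold $\mathbf x=0$. This submanifold projects isomorphically onto $B_0\cap U$, the group $C$ acts trivially on it, and $\mathbf y$ vanishes on it. Hence there are equivariant isomorphisms
\[
\cT_i|_U\cong\cO_{B_0\cap U}\otimes\textstyle\bigwedge^i\fh^*,
\]
and therefore
\[
c=\det(1-g\mid\fh^*)=\prod_{j=1}^{n-1}(1-\zeta^j)=n.\qedhere
\]
\end{proof}

The second step is to specialize to the torus.

\begin{lem}\label{lem:specialization}
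For any $\phi\in G_0^C(V)$, the restriction of $\tau_\phi$ to $M$ is a $\Z[\zeta]$-linear combination of characters of $M$.
\end{lem}

\begin{proof}
We may assume that $\phi$ is the class of an equivariant coherent sheaf $\cF$. This sheaf and its equivariant structure are defined over a finitely generated extension of $F$. Enlarging $R$ as in \S\ref{ss:degenerations} does not change $M$, by Lemma~\ref{lem:toric}, so we may assume that they are defined over $F$. Let $k$ be an algebraic closure of the residue field of $R$, and identify $\mu_n(k)=\mu_n(R)=\mu_n(\C)$.

Let $\cV\cong\cA^{n-1}$ be the kernel of the summation map $\cA^n\to\cA$. It is a smooth $R$-scheme on which $C$ acts by cyclic permutation. Its geometric special fibre $T$ is a torus, and $T(k)^C=\cA(k)[n]$. Each $p\in M$ defines a $C$-fixed section $s_p:\Spec R\to\cV$. By Lemma~\ref{lem:toric}, reduction gives an isomorphism $M\to T(k)^C$, which we write as $p\mapsto\bar p$.

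Choose a coherent subsheaf of the direct image of $\cF$ on $\cV$ whose generic fibre is $\cF$, and let $\widetilde\cF$ be the sum of its translates under $C$. This is an equivariant coherent sheaf on $\cV$ extending $\cF$. It is flat over $R$, because it has no $R$-torsion. Let $\cF_0$ be its pull-back to $T$.

Since $\cV$ is regular, the complex of $R[C]$-modules $Ls_p^*\widetilde\cF$ has bounded, finitely generated cohomology. Its derived tensor products over $R$ with $\C$ and with $k$ are the derived fibres of $\cF$ at $p$ and of $\cF_0$ at $\bar p$, respectively. As $R$ contains $1/n$ and $\zeta$, the complex is the direct sum of its eigencomplexes for $g$. Each of these is a perfect complex of $R$-modules, so it has the same Euler characteristic over $\C$ as over $k$. Thus
\[
\tau_\cF(p)=\tau_{\cF_0}(\bar p)\qquad\text{for all $p\in M$,}
\]
and the lemma follows from Corollary~\ref{cor:torus}.
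\end{proof}

We can now prove Theorem~\ref{thm:congruence}. Let $\alpha$ be algebraic. By Lemmas~\ref{lem:trace} and~\ref{lem:specialization}, there are elements $d_\psi\in\Z[\zeta]$, indexed by the characters $\psi$ of $M$, such that
\[
n\,(\alpha\cdot b_p)=\sum_\psi d_\psi\,\psi(p)\qquad\text{for all $p\in M$.}
\]
Multiply by $\chi(p)$ and sum over $p$. Since $|M|=n^2$, we get $n\,\widehat\alpha(\chi)=n^2d_{\chi^{-1}}$, as required. \qed

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:prime}}
\label{ss:proof-main}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}}]
By Lemma~\ref{lem:theta} and Corollary~\ref{cor:cuspidal}, $\Theta_tu$ is a cuspidal Hodge class. The map $\alpha\mapsto\sum_{p\in\Gamma}(\alpha\cdot b_p)b_p$ commutes with $\Gamma$ and sends $u$ to $\sum_{p\in M'}b_p$, so the same corollary gives~\eqref{eqn:formula}.

Choose a character $\chi$ of $M$ with $\chi(t)=\zeta$. By~\eqref{eqn:translation} and Lemma~\ref{lem:u},
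\[
\widehat{\Theta_tu}(\chi)=\prod_{\ell\mid n}\bigl(1-\zeta^{n/\ell}\bigr).
\]
Suppose that $m\,\Theta_tu$ is algebraic. By Theorem~\ref{thm:congruence}, $m\prod_{\ell}(1-\zeta^{n/\ell})$ is divisible by $n$ in $\Z[\zeta]$. Fix a prime $\ell$ dividing $n$, and a valuation $v$ of $\Q(\zeta)$ above $\ell$, normalized by $v(\ell)=1$. The factor $1-\zeta^{n/\ell}$ has valuation $1/(\ell-1)$, and the factors attached to the other primes have valuation $0$. Hence
\[
v(m)+\frac1{\ell-1}\geq v(n).
\]
As $v$ takes integer values on $\Q^\times$, this forces $v(m)\geq v(n)$ if $\ell$ is odd, and $v(m)\geq v(n)-1$ if $\ell=2$. So $n$ divides $2m$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:prime}}]
Here $M$ is a plane over $\F_\ell$. Let $\cP$ be the space of polynomial functions $M\to\F_\ell$ of degree at most $\ell-2$ without constant term. It has dimension $(\ell+1)(\ell-2)/2$. By polarization, it is spanned by the powers $\lambda^j$, where $\lambda$ is a nonzero linear form and $1\leq j\leq\ell-2$. Define
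\[
\rho:\Hb^{2\ell-2}(K)\to\cP^*,\qquad \rho(\alpha)(f):=\sum_{p\in M}(\alpha\cdot b_p)\,f(p).
\]

We claim that $\rho(\alpha)=0$ if $\alpha$ is algebraic. Given $\lambda$ and $s\in\F_\ell$, let $N_s$ be the sum of the integers $\alpha\cdot b_p$ over the $p\in M$ with $\lambda(p)=s$. By Theorem~\ref{thm:congruence} applied to the character $\zeta^\lambda$, the element $\sum_sN_s\zeta^s$ vanishes in
\[
\Z[\zeta]/\ell\cong\F_\ell[z]/(1+z+\dots+z^{\ell-1}).
\]
This means that the $N_s$ are all congruent modulo $\ell$. Hence $\rho(\alpha)(\lambda^j)=N_0\sum_{s\in\F_\ell}s^j=0$ for $1\leq j\leq\ell-2$, which proves the claim.

Now let $D\subset D^{\ell-1}(K)$ be the subgroup generated by the Hodge classes $\Theta_tu=u-t_*u$, for $t\in M\smallsetminus\{0\}$. It is killed by $\ell$, by~\eqref{eqn:formula}. We have $\rho(\Theta_tu)(f)=-f(t)$, and these evaluation maps span $\cP^*$. So $\rho$ induces a surjection of $\F_\ell$-vector spaces $D\to\cP^*$, and the theorem follows.
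\end{proof}

\section{Deformation}
\label{sec:deformation}

In this section we assume that $n\geq3$. We carry the class of Theorem~\ref{thm:main} to arbitrary polarized deformations.

\subsection{Notation and statement of the result}

A hyperk\"ahler manifold of dimension $2n-2$ is of \emph{generalized Kummer type} if it is deformation equivalent to $K(A)$. If $X$ is such a manifold and $h\in H^2(X,\Z)$ is an ample class, we denote by $\Def(X,h)$ a small ball around the origin in the base of the universal deformation of the pair $(X,h)$. For $s\in\Def(X,h)$, we write $X_s$ for the corresponding projective variety, and we identify its cohomology with that of $X$. A property holds for \emph{very general} $s$ if it holds outside a countable union of proper closed analytic subsets.

\begin{thm}\label{thm:deformation}
Let $(X,h)$ be any polarized variety of generalized Kummer type, of dimension $2n-2\geq4$. There exists $\alpha\in\Hb^{2n-2}(X)$ with the following properties:
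\begin{enumerate}
\item $\alpha$ is a Hodge class on $X_s$ for all $s\in\Def(X,h)$;
\item for very general $s\in\Def(X,h)$, the class $m\alpha$ is algebraic on $X_s$ only if $n$ divides $2m$.
\end{enumerate}
In particular, the integral Hodge conjecture fails for a very general $X_s$.
\end{thm}

\subsection{Preliminary results}

We will join $X$ to a generalized Kummer variety through manifolds on which $h$ need not be ample. For this reason we work with analytic cycles; on a projective manifold these are the same as algebraic cycles. The following lemma is standard; see for instance~\cite[\S5]{dp}.

\begin{lem}\label{lem:locus}
Let $\cX\to S$ be a smooth proper family over a ball, whose fibres $X_s$ carry K\"ahler forms depending smoothly on $s$. Let $\beta$ be a flat section of $\Hb^{2k}(X_s)$. Then the set of $s\in S$ such that $\beta$ is the class of an analytic cycle on $X_s$ is a countable union of closed analytic subsets.
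\end{lem}

\begin{proof}
For a flat section $\gamma$, consider the effective cycles of class $\gamma$ in the fibres. They form an open and closed subspace of the relative cycle space of $\cX/S$. The volume of such a cycle is the pairing of $\gamma$ with a power of the K\"ahler class, so it is bounded over compact subsets of $S$. By Bishop's compactness theorem (see~\cite{fujiki}), this subspace is proper over $S$. Hence the set $S_\gamma$ over which $\gamma$ is the class of an effective cycle is closed and analytic; here we set $S_0=S$. The set in the statement is $\bigcup_\gamma (S_\gamma\cap S_{\beta+\gamma})$.
\end{proof}

\begin{lem}\label{lem:hodge}
Let $A$ be an abelian surface. Any cuspidal class in $\Hb^{2n-2}(K(A))$ remains a Hodge class on all small deformations of $K(A)$.
\end{lem}

\begin{proof}
Since $n\geq3$, the group $\Gamma$ acts trivially on $H^2(K(A),\Z)$. By the local Torelli theorem it acts trivially on the base of the universal deformation, so it acts on every fibre; see~\cite[Theorem~2.1]{ht}. The Hodge bundles then decompose into eigenbundles of constant rank. For a character of order $n$, the eigenspace is of type $(n-1,n-1)$ on $K(A)$ by Proposition~\ref{prop:cuspidal}, and hence on every fibre.
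\end{proof}

Next we recall the global Torelli theorem. Fix a complex torus $A$ of dimension $2$. By~\cite{beauville}, the Beauville--Bogomolov lattice of $K(A)$ is an orthogonal sum
\[
\Lambda=H^2(A,\Z)\oplus\Z\delta,\qquad\delta^2=-2n.
\]
This decomposition is flat over $\cJ$ and compatible with Hodge structures, with $\delta$ of type $(1,1)$. The $K(A_J)$ therefore lie in a single connected component $\fM$ of the moduli space of $\Lambda$-marked hyperk\"ahler manifolds, and every manifold of generalized Kummer type of dimension $2n-2$ has a marking which places it in $\fM$. The space $\fM$ is a non-Hausdorff complex manifold, whose charts are bases of universal deformations. The period map
\[
\wp:\fM\to\Omega:=\{[\sigma]\in\PP(\Lambda\otimes\C)\mid\sigma^2=0,\ \sigma\cdot\bar\sigma>0\}
\]
is a local isomorphism. By theorems of Huybrechts and Verbitsky, $\wp$ is surjective, and its fibre over $[\sigma]$ is a single point whenever $\sigma^\perp\cap\Lambda$ is generated by a class of positive square; see~\cite[Theorem~2.2]{markman}.

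Let $h\in\Lambda$ have positive square. Since $h^\perp$ has signature $(2,4)$, the set $\Omega\cap h^\perp$ has two connected components, which are exchanged by complex conjugation.

\begin{prop}\label{prop:connected}
Let $\Omega_h$ be either component of $\Omega\cap h^\perp$. Then $\wp^{-1}(\Omega_h)$ is connected, and it contains a marked variety $K(E\times E)$, where $E$ is an elliptic curve with transcendental $j$-invariant.
\end{prop}

\begin{proof}
Let $\Omega_h^\circ\subset\Omega_h$ be the set of $[\sigma]$ such that $\sigma^\perp\cap\Lambda$ has rank one. It is the complement of countably many hypersurfaces, so it is connected and dense. The map $\wp^{-1}(\Omega_h^\circ)\to\Omega_h^\circ$ is a bijective local homeomorphism. Hence $\wp^{-1}(\Omega_h^\circ)$ is connected, and it is dense in $\wp^{-1}(\Omega_h)$. This proves the first assertion.

Write $h=\theta+c\delta$ with $\theta\in H^2(A,\Z)$, so that $\theta^2>0$. There is a basis $e_1,\dots,e_4$ of $H_1(A,\Z)$ in which
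\[
\theta=d_1\,e_1^*\wedge e_2^*+d_2\,e_3^*\wedge e_4^*,\qquad d_1,d_2>0,
\]
and this basis is positively oriented because $\theta^2>0$. For $z\in\C\smallsetminus\R$, let $J(z)$ be the complex structure obtained by sending $e_1,\dots,e_4$ to the vectors $(1,0)$, $(z,0)$, $(0,1)$, $(0,z)$ of $\C^2$. It belongs to $\cJ$ whichever half-plane contains $z$. We have $A_{J(z)}=E_z\times E_z$ with $E_z=\C/(\Z+\Z z)$, and $h$ has type $(1,1)$ on $K(A_{J(z)})$.

Choose $z$ so that $j(E_z)$ is transcendental; then so is its conjugate $j(E_{\bar z})$. The periods of $K(A_{J(z)})$ and $K(A_{J(\bar z)})$ are conjugate points of $\Omega\cap h^\perp$, so one of them lies in $\Omega_h$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:deformation}}

Choose a marking which places $X$ in $\fM$, and let $\Omega_h$ be the component containing its period. Cover $\wp^{-1}(\Omega_h)$ by balls which carry the restriction of a universal deformation, and which are small enough for Lemma~\ref{lem:locus} to apply. We may take $\Def(X,h)$ to be one of them.

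Say that such a ball $S$ is \emph{good} if there is a flat section $\alpha$ of $\Hb^{2n-2}(X_s)$ such that:
\begin{itemize}
\item[(a)] $\alpha$ is a Hodge class on every fibre;
\item[(b)] for very general $s\in S$, none of the classes $m\alpha$ with $n\nmid2m$ is the class of an analytic cycle on $X_s$.
\end{itemize}
By Lemma~\ref{lem:locus}, applied to each $m\alpha$, condition (b) holds as soon as its conclusion holds for a single $s\in S$.

Consider the point $K(E\times E)$ given by Proposition~\ref{prop:connected}. By Remark~\ref{rmk:examples}, the surface $E\times E$ has a toric degeneration. Theorem~\ref{thm:main} and Lemma~\ref{lem:hodge} then show that a small ball around this point is good; we include this ball in our cover.

Now suppose that $S$ is good, with section $\alpha$, and that $S'$ is another ball of the cover meeting $S$. Over some nonempty open ball $S''\subset S\cap S'$ the two families are isomorphic. Use such an isomorphism to transfer $\alpha$ to the second family, and extend it to a flat section over $S'$. The locus where this section is a Hodge class is a closed analytic subset of $S'$ containing $S''$, so it is all of $S'$. By Baire's theorem, $S''$ contains a point at which the conclusion of (b) holds. Hence $S'$ is good.

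Since $\wp^{-1}(\Omega_h)$ is connected, every ball of the cover is good. In particular $\Def(X,h)$ is good, which is the assertion of Theorem~\ref{thm:deformation}. \qed

\end{document}
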